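\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\scal}{\text{\rm scal}}
\newcommand{\Ric}{\text{\rm Ric}{}}
\newcommand{\Rm}{\text{\rm Rm}}
\newcommand{\diam}{\text{\rm diam}}
\newcommand{\vol}{\text{\rm vol}}
\newcommand{\av}{\mathop{\text{\rm av}}\nolimits}

\begin{document}

\title{Ancient Ricci flows with arbitrary curvature pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note concerns ancient solutions to the Ricci flow whose curvature is pinched, with no restriction on the size of the pinching constant. We consider smooth solutions of
\[\frac{\partial}{\partial t} g = -2 \, \Ric_{g(t)}\]
on a connected manifold $M$ of dimension $n$. A solution is complete if each metric $g(t)$ is complete, and ancient if it exists for all $t<0$.

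S.~Brendle, G.~Huisken, and C.~Sinestrari \cite{BHS} proved that a compact ancient solution has constant curvature in two situations: when $n=3$ and $\Ric \geq \rho \, \scal \, g$ for some $\rho>0$, and when $n \geq 4$ and the isotropic curvature of $M \times \mathbb{R}$ is at least $\rho \, \scal$. T.~Yokota \cite{Yokota} treated complete solutions, and J.H.~Cho and Y.~Li \cite{Cho-Li} extended the method to other curvature cones. These arguments require a family of convex cones preserved by the flow. They cannot give rigidity for small pinching constants, since there are non-round ancient solutions with pinched positive sectional curvature \cite{BKN}.

Several other results assume that the solution is noncollapsed. S.~Lynch and A.~Royo Abrego \cite{LR}, extending a theorem of L.~Ni \cite{Ni2}, showed that a noncollapsed Type I ancient solution with nonnegative complex sectional curvature is locally symmetric. Y.~Deng, G.~Wang, and Y.~Zhang \cite{DWZ} showed that a noncollapsed ancient solution with pinched Ricci curvature, and with bounded curvature on compact time intervals, is compact unless its tangent flows at infinity are Ricci flat cones. For steady and expanding solitons with pinched Ricci curvature, see \cite{Ni1}.

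We describe pinched ancient solutions in every dimension $n \geq 3$, without assuming compactness, bounded curvature, noncollapsing, or an invariant curvature condition. Given $\rho \in (0,\frac{1}{n}]$ and $\varepsilon \in [0,1]$, we say that a metric is $(\rho,\varepsilon)$-pinched if
\[\Ric \geq \rho \, \scal \, g \geq 0 \qquad \text{and} \qquad \sec \geq -\varepsilon \, \scal\]
at every point. A solution is $(\rho,\varepsilon)$-pinched if this holds at all times. For example, if the sectional curvature is pointwise $\delta$-pinched for some $\delta>0$, then the metric is $(\rho,0)$-pinched with $\rho=\rho(n,\delta)$.

\begin{theorem}
\label{ancient}
For each $n \geq 3$ and each $\rho$, there are constants $\varepsilon>0$ and $C$ with the following property. Let $(M,g(t))$ be a complete, $(\rho,\varepsilon)$-pinched ancient solution which is not flat. Then $M$ is compact, and
\[\frac{1}{C \, |t|} \leq \scal_{g(t)} \leq \frac{C}{|t|}, \qquad \diam(M,g(t)) \leq C \, \sqrt{|t|}\]
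for all sufficiently negative $t$.
\end{theorem}

The cigar soliton and the King-Rosenau solution show that Theorem \ref{ancient} fails for $n=2$. Under a topological assumption, we can identify the limit as $t \to -\infty$:

\begin{theorem}
\label{soliton}
In the setting of Theorem \ref{ancient}, suppose that one of the following conditions holds:
\begin{itemize}
\item[(i)] $\pi_2(M)$ is finite.
\item[(ii)] $\chi(M) \neq 0$.
\item[(iii)] $n$ is even and the sectional curvature is positive.
\end{itemize}
Then $\liminf_{t \to -\infty} |t|^{-n/2} \, \vol(M,g(t))>0$. Moreover, every sequence $t_k \to -\infty$ has a subsequence along which $|t_k|^{-1} g(t_k)$ converges smoothly, modulo diffeomorphisms, to a gradient shrinking soliton on $M$.
\end{theorem}

Conversely, if $M$ is compact and $|t|^{-1} g(t)$ converges to a metric with $\Ric>0$ and $\sec \geq 0$, then there is a $\rho$ such that, for every $\varepsilon>0$, the solution is $(\rho,\varepsilon)$-pinched at early times. Ancient solutions which emerge from a compact shrinking soliton have been parametrized by Y.~Li \cite{Li}. We do not know whether Theorem \ref{soliton} holds when none of (i)--(iii) is satisfied, and we do not classify the solitons that occur.

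The next result contains the two theorems of \cite{BHS} quoted above. It shows that only the Ricci tensor needs to be pinched.

\begin{theorem}
\label{symmetric}
Let $(M,g(t))$ be a complete ancient solution of dimension $n \geq 3$. Suppose that $\Ric \geq \rho \, \scal \, g$ for some $\rho>0$, and that $(M,g(t)) \times \mathbb{R}$ has nonnegative isotropic curvature for all $t$. Then either the solution is flat, or it is a compact locally symmetric space.
\end{theorem}

As in \cite{BHS}, the results on ancient solutions follow from an interior estimate:

\begin{theorem}
\label{interior}
For each $n \geq 3$ and each $\rho$, there are constants $\varepsilon>0$ and $A$ with the following property. Let $(M,g(t))$, $t \in [0,T]$, be a complete, $(\rho,\varepsilon)$-pinched solution. If $Q = \scal(x,t)$ satisfies $tQ \geq A$ at some point $(x,t)$, then $M$ is compact, and
\[\diam(M,g(t)) \leq A \, Q^{-1/2}, \qquad \inf_M \scal_{g(t)} \geq A^{-1} Q.\]
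\end{theorem}

In particular, $\scal \leq A/t$ if $M$ is noncompact. Estimates of this kind, under the stronger pinching condition of \cite{BHS}, are central to the work of Lee and Topping \cite{Lee-Topping} on Hamilton's pinching conjecture; see also \cite{DLSST}. Theorem \ref{interior} also gives a convergence theorem at finite-time singularities (Corollary \ref{finite.time}).

The proof of Theorem \ref{interior} is based on the divergence-free tensor
\[E = \frac{1}{2} \, \scal \, g - \Ric.\]
In Section \ref{einstein}, we show that $E$ is uniformly positive. In Section \ref{central}, we bound the curvature near the midpoint of a long geodesic. If Theorem \ref{interior} were false, there would be a point of large curvature surrounded by a nearly conical region. We study this region in Section \ref{cone}. In Section \ref{flux}, we show that the flux of $E$ through large spheres grows faster than the curvature bound permits. This last step is related to the gap theorems for asymptotically flat manifolds of nonnegative curvature \cite{Drees}, \cite{PT2}.

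\section{A lower bound for the Einstein tensor}
\label{einstein}

In Sections \ref{einstein}--\ref{flux}, all solutions are complete and $(\rho,1)$-pinched, and $n \geq 3$. We write $u = \scal$ and $\Box = \frac{\partial}{\partial t} - \Delta$. Unless stated otherwise, $c$ and $C$ denote positive constants which depend only on $n$ and $\rho$. The pinching condition implies $|\Rm| \leq Cu$. Since $\Ric \geq 0$, distances do not increase in time. Hence $B_s(y,r) \subset B_t(y,r)$ for $s \leq t$.

We will use two standard facts. First, suppose that $u \leq C r^{-2}$ on $B_t(y,r)$ for all $t \in [-r^2,0]$. Pull the solution back to a ball of radius $cr$ in $T_y M$ by the exponential map of $g(0)$. By Shi's estimates, the resulting metrics satisfy scale invariant bounds of all orders for $t \in [-cr^2,0]$. We call this solution the local cover at $y$. Since
\[0 \leq \Box u = 2 \, |\Ric|^2 \leq 2u^2,\]
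the parabolic Harnack inequality applies to $u$ on local covers, with uniform constants.

Second, given $s>0$, choose a smooth convex function $\varphi$ such that $\varphi = 2s$ on $[0,s]$, $\varphi(a)=a$ for $a \geq 3s$, and $\varphi'' \leq C/s$. Put $D = \varphi(d_t(y,\cdot))$. If $u \leq s^{-2}$ on $B_t(y,s)$, then Lemma 8.3 in \cite{Perelman} gives
\begin{equation}
\label{distance}
d_t(y,\cdot) \leq D \leq d_t(y,\cdot)+2s, \qquad \Box D \geq -\frac{C}{s}
\end{equation}
on all of $M$, in the barrier sense.

\begin{lemma}
\label{E.bound}
Let $\theta = \rho^2/16$. Suppose that the solution is $(\rho,\varepsilon)$-pinched with $\varepsilon \leq \rho^2/(4n)$. Moreover, suppose that $L \geq 10$ and $u \leq 1$ on $B_t(y,L)$ for all $t \in [-L,0]$. Then
\[E \geq (2\theta \, u - C L^{-1/2}) \, g\]
at the point $(y,0)$.
\end{lemma}

\textbf{Proof.}
Let $\beta = 2\theta$, and let $\ell$ be the largest eigenvalue of the tensor $\beta u \, g - E = \Ric - (\frac{1}{2}-\beta) \, u \, g$. Consider a point where $\ell \geq 0$. Let $e_1,\hdots,e_n$ be an orthonormal eigenbasis of the Ricci tensor, with eigenvalues $\lambda_1 \leq \hdots \leq \lambda_n$. Then $\lambda_n \geq (\frac{1}{2}-\beta) \, u$. For $p<n$, we have
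\[\sec(e_n,e_p) \leq \lambda_p + (n-2) \, \varepsilon u.\]
The evolution equation for the Ricci tensor therefore gives
\begin{align*}
\Box \ell &\leq 2 \sum_{p<n} \sec(e_n,e_p) \, \lambda_p - (1-2\beta) \, |\Ric|^2 \\
&\leq \sum_{p<n} \lambda_p^2 - \lambda_n^2 + (2\beta+2n\varepsilon) \, u^2
\end{align*}
in the barrier sense. The last sum has at least two terms, and $\lambda_p \geq \rho u$. Hence
\[\sum_{p<n} \lambda_p^2 \leq (u-\lambda_n)^2 - 2\rho^2 u^2 \leq \lambda_n^2 + (2\beta - 2\rho^2) \, u^2.\]
Since $\ell \leq u$, we obtain $\Box \ell \leq -\rho^2 \ell^2$ wherever $\ell \geq 0$.

Let $D$ be as in (\ref{distance}) with $s=1$. Consider the function $W = \ell - \frac{2}{L} \, (D-t)$ on the compact set where $d_t(y,\cdot) \leq L/2$ and $-L \leq t \leq 0$. We have $W \leq 0$ on the parabolic boundary. At a positive maximum of $W$, we have $\rho^2 \ell^2 \leq C/L$. Thus $W \leq C L^{-1/2}$, and the assertion follows. \\

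\section{The curvature near the midpoint of a long geodesic}
\label{central}

We say that a point $y$ is $(r,e)$-central at time $t$ if there are points $z_+$ and $z_-$ such that
\[d_t(y,z_\pm) \leq r+e, \qquad d_t(z_+,z_-) \geq 2(r-e).\]
In this case, every point at distance at most $e'$ from $y$ is $(r,e+e')$-central.

We first show that this property persists backward in time. No curvature bound is available near $z_\pm$, so these points must be allowed to move. The argument is a deterministic variant of the contraction property of McCann and Topping \cite{MT}.

\begin{lemma}
\label{transfer}
Suppose that $y$ is $(r,e)$-central at time $0$, and that $u \leq s^{-2}$ on $B_t(y,s)$ for all $t \in [-\tau,0]$. Then $y$ is $(r,e+C(s+\tau/s))$-central at time $-\tau$.
\end{lemma}

\textbf{Proof.}
Let $z$ be one of the points $z_\pm$. For $t<0$, consider Perelman's function
\[\bar{L}(q,t) = 2\sqrt{-t} \, \inf_\gamma \int_0^{-t} \sqrt{\sigma} \, \big ( u(\gamma(\sigma),-\sigma) + |\gamma'(\sigma)|_{g(-\sigma)}^2 \big ) \, d\sigma,\]
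where the infimum is over curves from $z$ to $q$. Since $u \geq 0$ and $g(-\sigma) \geq g(0)$, we have $\bar{L}(q,t) \geq d_0(z,q)^2$. Moreover, minimizers exist, and $\Box \bar{L} \geq -2n$ in the barrier sense (see \cite{Perelman}, (7.15), and \cite{Ye}).

Let $D$ be as in (\ref{distance}), and put $W = D + (\bar{L} + C_1 t)/s$. If $C_1$ is large, then $\Box W>0$. As $W$ is proper, its minimum over $M$ is nondecreasing in $t$. Furthermore, $W(z,t) \to D(z,0)$ as $t \to 0$. Consequently, there is a point $z'$ such that
\begin{equation}
\label{new.point}
d_{-\tau}(y,z') + \frac{d_0(z,z')^2}{s} \leq d_0(y,z) + 2s + \frac{C_1 \tau}{s}.
\end{equation}
On the other hand, $d_{-\tau}(y,z') \geq d_0(y,z) - d_0(z,z')$. Substituting this into (\ref{new.point}) gives $d_0(z,z') \leq C(s+\tau/s)$.

We obtain two points $z_\pm'$ in this way. By (\ref{new.point}), they satisfy $d_{-\tau}(y,z_\pm') \leq r+e+C(s+\tau/s)$. In addition,
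\[d_{-\tau}(z_+',z_-') \geq d_0(z_+',z_-') \geq 2(r-e) - C(s+\tau/s).\]
This proves the assertion. \\

\begin{lemma}
\label{pointwise}
There are constants $\delta_0>0$ and $C_0$ with the following property. Suppose that the solution is defined on $[-r^2,0]$, and that $\sec \geq -r^{-2}$ on $B_0(y,20r) \times [-r^2,0]$. If $y$ is $(r,\delta_0 r)$-central at time $0$, then $u(y,0) \leq C_0 r^{-2}$.
\end{lemma}

\textbf{Proof.}
We may assume that $r=1$. Suppose that $Q_0 = u(y,0)$ is large. Starting from $(y_0,t_0) = (y,0)$, we define points $(y_k,t_k)$ inductively. Let $Q_k = u(y_k,t_k)$. Suppose that there is a time $t \in [t_k-Q_k^{-1},t_k]$ at which $u \geq 4Q_k$ somewhere in the closed ball $\bar{B}_t(y_k,Q_k^{-1/2})$. Then we let $t_{k+1}$ be the latest such time, and $y_{k+1}$ a corresponding point. If there is no such time, we stop.

We have $Q_k \geq 4^k Q_0$, $t_k \geq -2Q_0^{-1}$, and $d_0(y,y_k) \leq 2Q_0^{-1/2}$. Hence the process ends at some point $(\bar{y},\bar{t})$, with $\bar{Q} = u(\bar{y},\bar{t}) \geq Q_0$. By the choice of $t_{k+1}$, Lemma \ref{transfer} applies on each nontrivial interval $[t_{k+1},t_k]$, with $s = \frac{1}{2} Q_k^{-1/2}$. Summing the errors, we find that $\bar{y}$ is $(1,e)$-central at time $\bar{t}$, where
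\[e = \delta_0 + C Q_0^{-1/2}.\]

From now on, we work at time $\bar{t}$ with the metric $\bar{Q} \, g(\bar{t})$. By Shi's estimates, $u \geq \frac{1}{2}$ on $B(\bar{y},2c)$ for some $c \leq 1$. Fix $a \geq 4$ such that $\frac{n-1}{a-1} \leq \frac{\rho c}{16}$. If $Q_0$ is large and $e$ is small, we can choose points $w_\pm$ at distance $a$ from $\bar{y}$ on minimizing geodesics from $\bar{y}$ to $z_\pm$. Consider the excess function
\[\psi = d(w_+,\cdot) + d(w_-,\cdot) - d(w_+,w_-) \geq 0.\]
The comparison angle of $z_+$ and $z_-$ at $\bar{y}$ is at least $\pi - C\sqrt{e}$. By Toponogov's theorem, the same holds for $w_+$ and $w_-$. Hence $\psi(\bar{y}) \leq Cae$.

We next bound $\psi(\bar{y})$ from below, following Abresch and Gromoll \cite{AG}. Let $q \in B(\bar{y},c)$, and let $\gamma: [0,l] \to M$ be a minimizing geodesic from $w_\pm$ to $q$. The final segment of $\gamma$ of length $c$ lies in a region where $\Ric \geq \frac{\rho}{2} \, g$. The second variation formula gives
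\[\Delta d(w_\pm,\cdot)(q) \leq \frac{n-1}{l} - \int_0^l \frac{\sigma^2}{l^2} \, \Ric(\gamma',\gamma') \, d\sigma \leq -\frac{\rho c}{16}\]
in the barrier sense. Thus $\psi + \frac{\rho c}{32n} \, d(\bar{y},\cdot)^2$ is superharmonic on $B(\bar{y},c)$. This implies $\psi(\bar{y}) \geq \frac{\rho c^3}{32n}$. If $\delta_0$ is small and $Q_0$ is large, this is a contradiction. \\

\begin{proposition}
\label{decay}
There is a constant $\delta>0$ with the following property. Suppose that the solution is defined on $[-2r^2,0]$, and that $\sec \geq -r^{-2}$ on $B_0(y,30r) \times [-2r^2,0]$. If $y$ is $(r,\delta r)$-central at time $0$, then $u \leq (\delta r)^{-2}$ on $B_t(y,\delta r)$ for all $t \in [-\delta^2 r^2,0]$.
\end{proposition}

\textbf{Proof.}
Let $s = \delta r$, with $\delta$ small. By Lemma \ref{pointwise}, $u \leq \frac{1}{2} s^{-2}$ on $\bar{B}_0(y,s)$. Suppose now that $\tau \leq s^2$, and that $u \leq s^{-2}$ on $B_t(y,s)$ for all $t \in [-\tau,0]$. By Lemma \ref{transfer}, every point of $\bar{B}_{-\tau}(y,s)$ is $(r,Cs)$-central at time $-\tau$. If $C\delta \leq \delta_0$ and $2C_0\delta^2 \leq 1$, then Lemma \ref{pointwise} gives $u \leq \frac{1}{2} s^{-2}$ on this ball at time $-\tau$. The assertion follows by continuity. \\

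\section{The conical region}
\label{cone}

In this section, we consider a sequence of complete solutions $(M_i,g_i(t))$, $t \in [-L_i^2,0]$, which are $(\rho,\varepsilon_i)$-pinched. We assume that $L_i \to \infty$, $\varepsilon_i \to 0$, and
\begin{equation}
\label{sequence}
u \leq 1 \text{ on } B_0(x_i,L_i) \times [-L_i^2,0], \quad u(x_i,0) = \tfrac{1}{4}, \quad \diam(M_i,g_i(0)) \to \infty.
\end{equation}
The diameters are allowed to be infinite. We write $d = d_{g_i(0)}(x_i,\cdot)$. Unless a time is indicated, all quantities refer to time $0$.

After passing to a subsequence, $(M_i,g_i(0),x_i)$ converges in the pointed Gromov-Hausdorff sense to a noncompact Alexandrov space of nonnegative curvature. Let $\mathcal{C}$ be the asymptotic cone of this space, and let $m \geq 1$ be the dimension of $\mathcal{C}$. We denote the distance from the vertex of $\mathcal{C}$ by $|\cdot|$. We refer to \cite{BBI} for the facts about Alexandrov spaces used below.

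We say that a statement holds \emph{far out} if there is an $r_0$ with the following property: for every $R>r_0$ and all sufficiently large $i$ (depending on $R$), the statement holds at every point of $M_i$ with $r_0 \leq d \leq R$.

If a statement fails to hold far out, then it fails at points $y_j \in M_{i_j}$ with $d(y_j) \to \infty$. Here, we may take $i_j$ as large as we wish compared to a prescribed upper bound for $d(y_j)$. We rescale parabolically so that $d(y_j)=1$. If $i_j$ grows fast enough, then the rescaled manifolds converge to $\mathcal{C}$ at time $0$, and $\sec \geq -o(1)$ on $\{d \leq a\} \times [-a^2,0]$ for each $a$. We may also arrange that the statements already known to hold far out hold on each annulus $\{a^{-1} \leq d \leq a\}$ for large $j$. We call this a \emph{blow-down sequence}.

\begin{lemma}
\label{basic}
The cone $\mathcal{C}$ is not a line. For each $R$, there is a $\kappa(R)>0$ such that $u \geq \kappa(R)$ on $\{d \leq R\}$ for large $i$. Moreover, far out we have $E \geq \theta u \, g$ and
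\begin{equation}
\label{quadratic}
u(y,t) \leq C \, d(y)^{-2} \quad \text{for} \quad -c \, d(y)^2 \leq t \leq 0.
\end{equation}
\end{lemma}

\textbf{Proof.}
Suppose that $\mathcal{C}$ is a line. For each large $r$, the point $x_i$ is then $(r,\delta r)$-central when $i$ is large. By Proposition \ref{decay}, this contradicts $u(x_i,0) = \frac{1}{4}$.

Shi's estimates give $u(x_i,-c) \geq \frac{1}{8}$. Applying the Harnack inequality along a chain of local covers, we obtain the lower bound $u \geq \kappa(R)$. Together with Lemma \ref{E.bound}, this gives $E \geq \theta u \, g$ on $\{d \leq R\}$ for large $i$.

Finally, in a blow-down sequence, $y_j$ subconverges to the midpoint of a radial segment of length $1$. Hence $y_j$ is $(\frac{1}{2},o(1))$-central, and (\ref{quadratic}) follows from Proposition \ref{decay}. \\

Thus either $\mathcal{C}$ is a half-line, or $m \geq 2$. In the second case, annuli in $\mathcal{C}$ are connected, and we can improve (\ref{quadratic}).

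\begin{lemma}
\label{flat}
Suppose that $m \geq 2$. For each $\eta>0$, we have $d^2 u \leq \eta$ far out.
\end{lemma}

\textbf{Proof.}
Suppose that there is a blow-down sequence with $u(y_j,0) \geq \eta$. We write $x_j$ for the base points. In this proof, constants may depend on $\eta$ and $\mathcal{C}$. Fix a small number $\tau>0$. By (\ref{quadratic}) and Shi's estimates, $u(y_j,-2\tau) \geq \eta/2$. Since annuli in $\mathcal{C}$ are connected, the Harnack inequality gives a uniform positive lower bound for $u$ on $\{1 \leq d \leq 2\} \times [-\tau,0]$. The Ricci tensor is pinched, so $g(-\tau) \geq (1+c) \, g(0)$ on this annulus. Hence there is a $b>0$ such that
\begin{equation}
\label{longer}
d_{-\tau}(x_j,\cdot) \geq d + b \quad \text{on } \{d \geq 2\}.
\end{equation}
On the other hand, (\ref{quadratic}) implies
\begin{equation}
\label{distortion}
g(0) \leq g(-\tau) \leq (1+C d^{-2}) \, g(0) \quad \text{on } \{\tfrac{1}{4} \leq d \leq a\}
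\end{equation}
for each $a$ and all large $j$.

Let $Y$ be a pointed Gromov-Hausdorff limit of the metrics $g(-\tau)$, based at $y_j$. Then $Y$ is an Alexandrov space of nonnegative curvature. The identity maps subconverge to a $1$-Lipschitz map $\pi: Y \to \mathcal{C}$. By (\ref{distortion}), $\pi$ is a locally bi-Lipschitz homeomorphism over the set $\{|\cdot|>\frac{1}{2}\}$. In particular, $Y$ has dimension $m$. For each Borel set $S \subset \{|\cdot| \geq 1\}$, we have
\begin{equation}
\label{measure}
\mathcal{H}^m(S) \leq \mathcal{H}^m(\pi^{-1}(S)) \leq \int_S (1+C \, |\cdot|^{-2}) \, d\mathcal{H}^m.
\end{equation}
Let $\omega$ denote the measure of the unit ball around the vertex of $\mathcal{C}$. Lifting radial segments, we see that a ball of large radius $a$ around a fixed point of $Y$ contains the preimage of $\{1 \leq |\cdot| \leq a-C\}$. By (\ref{measure}) and the Bishop-Gromov inequality for Alexandrov spaces,
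\begin{equation}
\label{volume}
\mathcal{H}^m(B_Y(q,a)) \geq \omega \, a^m \quad \text{for all $q \in Y$ and $a>0$}.
\end{equation}

We claim that $\pi^{-1}(\{|\cdot| \leq 1\})$ is bounded. Otherwise, the compact set $\pi^{-1}(\{|\cdot|=1\})$ separates two ends of $Y$. By the splitting theorem, $Y$ is then the product of a line and a compact space. This contradicts (\ref{volume}), since $m \geq 2$.

It follows that $d_{-\tau}(x_j,y_j)$ is bounded. Indeed, a minimizing geodesic from $y_j$ to $x_j$ meets the set $\{d=1\}$ for the last time at a bounded distance from $y_j$, and afterwards stays in $\{d<1\}$. Let $x_\infty \in Y$ be a limit of the points $x_j$. By (\ref{longer}), the ball $B_Y(x_\infty,a+b)$ is contained in $\pi^{-1}(\{|\cdot| \leq a\})$ for $a \geq 2$. Using (\ref{measure}) and (\ref{volume}), we obtain
\[\omega \, (a+b)^m \leq \omega \, a^m + C + C \int_1^a r^{m-3} \, dr = \omega \, a^m + o(a^{m-1})\]
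as $a \to \infty$. This is a contradiction. \\

We next smooth the distance function, using the convolution of Greene and Wu \cite{GW}.

\begin{lemma}
\label{smoothing}
For each small $\eta>0$, there are smooth functions $f$, defined far out, with the following properties. If we put $A = f \, \nabla^2 f$ and $H = \text{\rm tr}(A)$, then far out
\begin{equation}
\label{f.bounds}
\Big | \frac{f}{d}-1 \Big | + \big | |\nabla f|-1 \big | + |A(\nabla f,\cdot)| \leq \eta, \qquad -\eta \, g \leq A \leq (1+\eta) \, g.
\end{equation}
If $m=1$, then far out the oscillation of $H$ on each level set of $f$ is at most $\eta$.
\end{lemma}

\textbf{Proof.}
Fix a smooth radial probability density $\chi$ supported in the unit ball of $\mathbb{R}^n$, and put
\[d^{(s)}(y) = \int_{T_y M} d(\exp_y(sv)) \, \chi(v) \, dv.\]
By (\ref{quadratic}), local covers exist far out at a scale comparable to $d$. Choose a smooth function $\zeta \geq 0$ which is supported in $(\frac{1}{4},4)$ and equal to $1$ on $[\frac{1}{2},2]$. For small $c$, the function $\varrho = \sum_k 2^k \, \zeta(2^{-k} \, d^{(c2^k)})$ is comparable to $d$, and it satisfies $|\nabla^l \varrho| \leq C(l) \, d^{1-l}$ for all $l$. We define
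\[f(y) = d^{(\sigma \varrho(y))}(y),\]
where $\sigma>0$ is small.

It suffices to verify the assertions along a blow-down sequence. After passing to a subsequence, the local covers at $y_j$ converge smoothly, and the lifts of $d$ converge uniformly to a function $d_\infty$. Since $f$ is obtained by integrating $d$ against a smooth kernel, the lifts of $f$ converge smoothly.

By Toponogov's theorem, the second derivative of $\frac{1}{2} d_\infty^2$ along each unit speed geodesic is at most $1$. We claim that $d_\infty$ is convex. Let $\gamma$ be a unit speed geodesic in the limit, and let $\bar{\gamma}$ be its image in $\mathcal{C}$. Let $z$ be the point with $|z|=a$ on the ray from the vertex through $\bar{\gamma}(0)$, where $a$ is large. Put $F(s) = \text{\rm dist}(z,\bar{\gamma}(s))$. Then $d_\infty(\gamma(s)) \geq a-F(s)$, with equality for $s=0$. Toponogov's theorem gives $F(s)^2+F(-s)^2 \leq 2F(0)^2+2s^2$. Hence
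\[d_\infty(\gamma(s)) + d_\infty(\gamma(-s)) - 2 \, d_\infty(\gamma(0)) \geq -\frac{s^2}{F(0)}.\]
Letting $a \to \infty$ proves the claim.

Consequently, $d_\infty$ is of class $C^{1,1}$, and $0 \leq d_\infty \nabla^2 d_\infty \leq g$. The function $d_\infty$ is $1$-Lipschitz, and it has slope $1$ along limits of minimizing geodesics from $x_j$. Therefore $|\nabla d_\infty|=1$, and $\nabla^2 d_\infty(\nabla d_\infty,\cdot)=0$ almost everywhere. If we fix a smooth orthonormal frame, then the limit of $f$ is an average of functions $d_\infty \circ \Psi_v$, where $\Psi_v(y) = \exp_y(\sigma \varrho(y) v)$. The maps $\Psi_v$ are $C\sigma$-close to the identity in $C^2$. Thus (\ref{f.bounds}) holds in the limit with $C\sigma$ in place of $\eta$, and $|\nabla f - \nabla d_\infty| \leq C\sigma$. We fix $\sigma$ so that $C\sigma<\eta$.

Suppose finally that $\mathcal{C}$ is a half-line. The functions $f$ are increasing, with slope at least $\frac{1}{2}$, along minimizing geodesics from $x_j$. Hence they subconverge to a strictly increasing function on $\mathcal{C}$ minus the vertex. It follows that the level set of $f$ through $y_j$ has extrinsic diameter $o(1)$. Since $|\nabla H| \leq C(\sigma)$ near $y_j$, the last assertion follows. \\

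The final result of this section shows that the curvature cannot concentrate on a small set. We denote the average over a set $S$ by $\av_S$.

\begin{lemma}
\label{holder}
Let $p = \frac{n}{n-1}$. If $c$ is sufficiently small and $s = c \, d(y)$, then far out
\[\big ( \av_{B(y,s)} u^p \big )^{1/p} \leq C \, \av_{B(y,6s)} u.\]
\end{lemma}

\textbf{Proof.}
We use the following inequality of D.~Serre \cite{Serre1}, \cite{Serre2}. If $S$ is a smooth, compactly supported field of positive semidefinite symmetric matrices on $\mathbb{R}^n$, then
\[\int (\det S)^{\frac{1}{n-1}} \leq C(n) \, \Big ( \int |\text{\rm div} \, S| \Big )^{\frac{n}{n-1}}.\]
Let $\tilde{B}_a$ be the ball of radius $a$ in the local cover at $y$. We assume that $c$ is so small that $\tilde{B}_{20s}$ is defined. In normal coordinates, the contracted Bianchi identity gives $|\partial_j E^{ij}| \leq Cu/s$. Moreover, $\theta u \, g \leq E \leq u \, g$. Applying Serre's inequality to the product of $E^{ij}$ and a cutoff function, we obtain
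\begin{equation}
\label{upstairs}
\big ( \av_{\tilde{B}_{3s}} u^p \big )^{1/p} \leq C \, \av_{\tilde{B}_{6s}} u.
\end{equation}

To pass to $M_i$, we count preimages as in \cite{CGT}. For $a \leq 6s$, let $N(a)$ be the largest number of preimages in $\tilde{B}_a$ of a point in $B(y,a)$. Any two points of $B(y,a)$ are joined by a path of length less than $2a$. Lifting such paths, we see that every point of $B(y,a)$ has at least $N(a)$ preimages in $\tilde{B}_{3a}$. Hence $N(a) \, \vol \, B(y,a)$ is comparable to $a^n$. This implies
\[\av_{B(y,s)} u^p \leq C \, \av_{\tilde{B}_{3s}} u^p, \qquad \av_{\tilde{B}_{6s}} u \leq C \, \av_{B(y,6s)} u.\]
The assertion now follows from (\ref{upstairs}). \\

\section{Proof of Theorem \ref{interior}}
\label{flux}

\begin{proposition}
\label{no.sequence}
There is no sequence of solutions with the properties assumed in Section \ref{cone}.
\end{proposition}

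\textbf{Proof.}
Suppose that such a sequence exists. Fix a small number $\eta>0$, and let $f$, $A$, and $H$ be as in Lemma \ref{smoothing}. Choose $r_0$ so that the far out statements of Section \ref{cone} hold beyond $r_0$. Let $r_1 = 8r_0$ and $R = 2^N r_1$, where $N$ is a large integer. We take $i$ so large that these statements hold for $r_0 \leq d \leq 8R$. The constants $C$ below are independent of $\eta$, $N$, and $i$.

For $r_1/2 \leq r \leq 2R$, the level set $\Sigma_r = \{f=r\}$ is a nonempty compact hypersurface with unit normal $\nu = \nabla f/|\nabla f|$. We define
\[a(r) = \int_{\Sigma_r} |\nabla f|, \qquad \Phi(r) = \int_{\Sigma_r} E(\nabla f,\nu), \qquad \gamma(r) = \frac{r \, \Phi'(r)}{\Phi(r)}.\]
Note that $\Phi(r)$ is comparable to $\int_{\Sigma_r} u>0$. Furthermore, let
\[\bar{H}(r) = \av_{\Sigma_r} H, \quad V(r) = \av_{\Sigma_r} (H-\bar{H})^2, \quad w(r) = \frac{\int_{\Sigma_r} u \, |H-\bar{H}|}{\int_{\Sigma_r} u}.\]
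For a function $\phi$ of $r$, we write $\langle \phi \rangle = \frac{1}{N \log 2} \int_{r_1}^R \phi \, \frac{dr}{r}$. Since $E$ is divergence-free, the divergence theorem and the co-area formula give
\begin{equation}
\label{derivatives}
\frac{r \, a'}{a} = \bar{H} + O(\eta), \qquad r \, \Phi' = \int_{\Sigma_r} \frac{\langle E,A \rangle}{|\nabla f|}.
\end{equation}
In particular, $|r a'/a| + |\gamma| \leq C$.

\textit{Step 1: Lower bounds for $\gamma$.} Since $E \geq 0$ and $A \geq -\eta g$, we have $\langle E,A \rangle \geq -C\eta u$. Moreover, (\ref{f.bounds}) implies $\langle \Ric,A \rangle \leq u - \Ric(\nu,\nu) + C\eta u$. Using the identity $\frac{1}{2} u = E(\nu,\nu)+\Ric(\nu,\nu)$, we obtain
\[\langle E,A \rangle = \frac{1}{2} \, uH - \langle \Ric,A \rangle \geq (H-2) \, E(\nu,\nu) + (H-1) \, \Ric(\nu,\nu) - C\eta u.\]
By the pinching condition, $\Ric(\nu,\nu) \geq \rho u \geq 2\rho \, E(\nu,\nu)$. Hence
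\[\langle E,A \rangle \geq \big ( H-2+2\rho \, (H-1) \big ) \, E(\nu,\nu) - C\eta u\]
wherever $H \geq 1$. This inequality also holds where $H<1$, because the first term on the right is then negative. Integrating over $\Sigma_r$ gives
\begin{equation}
\label{gamma.lower}
\gamma \geq -C\eta, \qquad \gamma \geq \bar{H}-2+2\rho \, (\bar{H}-1) - C\eta - Cw.
\end{equation}

\textit{Step 2: The function $H$ is nearly constant on most level sets.} We claim that
\begin{equation}
\label{variance}
\langle V \rangle \leq C \, (\eta + N^{-1}).
\end{equation}
For $m=1$, this follows from Lemma \ref{smoothing}. Suppose that $m \geq 2$. Let $P(r)$ be the flux of the vector field $\Delta f \, \nabla f - \nabla_{\nabla f} \nabla f$ through $\Sigma_r$. The divergence of this vector field is
\[(\Delta f)^2 - |\nabla^2 f|^2 - \Ric(\nabla f,\nabla f).\]
The function $h = rP/a$ satisfies $h = \bar{H}+O(\eta)$. Using (\ref{derivatives}) and Lemma \ref{flat}, we compute
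\begin{align*}
r \, h' &= h + \frac{r^2 P'}{a} - h \, \frac{r \, a'}{a} \\
&= \bar{H} + \av_{\Sigma_r}(H^2-|A|^2) - \bar{H}^2 + O(\eta) \\
&= V + \av_{\Sigma_r}(H-|A|^2) + O(\eta).
\end{align*}
The eigenvalues of $A$ lie in $[-\eta,1+\eta]$, so $H-|A|^2 \geq -C\eta$. Hence $r h' \geq V - C\eta$. Since $|h| \leq C$, the estimate (\ref{variance}) follows.

\textit{Step 3: An estimate for $w$.} For $r_1 \leq r \leq R/2$, consider the annuli
\[U = \{r \leq f \leq 2r\}, \qquad U' = \{r/2 \leq f \leq 4r\}.\]
By the Bishop-Gromov inequality, $U$ is covered by a bounded number of balls as in Lemma \ref{holder}, each of volume comparable to that of $U$ and $U'$. Therefore
\[(\av_U u^p)^{1/p} \leq C \, \av_{U'} u.\]
Both $a$ and $\Phi$ vary by at most a bounded factor on $[r/2,4r]$. Using the co-area formula, H\"older's inequality, and the bound $|H-\bar{H}| \leq C$, we obtain
\[\int_r^{2r} w \, \frac{ds}{s} \leq C \, \frac{\av_U (u \, |H-\bar{H}|)}{\av_{U'} u} \leq C \, \big ( \av_U |H-\bar{H}|^n \big )^{1/n} \leq C \, \Big ( \int_r^{2r} V \, \frac{ds}{s} \Big )^{1/n}.\]
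We sum this inequality over dyadic intervals. Jensen's inequality and (\ref{variance}) give
\begin{equation}
\label{w.small}
\langle w \rangle \leq C \, (\eta+N^{-1})^{1/n}.
\end{equation}

\textit{Step 4: An upper bound for $\gamma$.} By Lemma \ref{basic}, we have
\[\Phi(R) \leq C R^{-2} \, a(R), \qquad \Phi(r_1) \geq \theta \, \kappa(2r_1) \, a(r_1).\]
In view of (\ref{derivatives}), this implies
\begin{equation}
\label{gamma.upper}
\langle \gamma \rangle \leq \langle \bar{H} \rangle - 2 + C\eta + \frac{C'}{N},
\end{equation}
where $C'$ depends on $r_1$, but not on $N$ or $i$.

Combining (\ref{gamma.upper}) with the first inequality in (\ref{gamma.lower}), we obtain
\[\langle \bar{H} \rangle \geq 2 - C\eta - \frac{C'}{N}.\]
Combining it with the second inequality in (\ref{gamma.lower}) and with (\ref{w.small}), we obtain
\[2\rho \, (\langle \bar{H} \rangle - 1) \leq C \, (\eta+N^{-1})^{1/n} + \frac{C'}{N}.\]
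If we first choose $\eta$ small and then $N$ large, these two inequalities contradict each other. \\

\begin{corollary}
\label{local}
There are constants $\varepsilon>0$, $L$, and $K$ with the following property. Let $g(t)$, $t \in [-L^2,0]$, be a complete, $(\rho,\varepsilon)$-pinched solution. Suppose that $u \leq 1$ on $B_0(x,L) \times [-L^2,0]$ and $u(x,0)=\frac{1}{4}$. Then $\diam(M,g(0)) \leq K$, and $u(\cdot,0) \geq K^{-1}$.
\end{corollary}

\textbf{Proof.}
The diameter bound is a restatement of Proposition \ref{no.sequence}. After enlarging $L$ and $K$, the lower bound for $u$ follows from the Harnack inequality, as in the proof of Lemma \ref{basic}. \\

We can now prove Theorem \ref{interior}. Let $\varepsilon$, $L$, and $K$ be as in Corollary \ref{local}, and let $A = \max\{L^2,K\}$. Put $(x_0,t_0) = (x,t)$ and $Q_k = u(x_k,t_k)$. If $u>4Q_k$ at some point of
\[B_{t_k} \big ( x_k,L \, (4Q_k)^{-1/2} \big ) \times \big [ t_k - L^2 \, (4Q_k)^{-1},t_k \big ],\]
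we take such a point as $(x_{k+1},t_{k+1})$. The total length of these time intervals is at most $L^2/(3Q) \leq t/3$, and $d_t(x,x_k) \leq L \, Q^{-1/2}$. Hence the process ends at some point $(x_k,t_k)$, with $Q_k \geq Q$.

We apply Corollary \ref{local} to the solution rescaled by the factor $4Q_k$. It follows that $M$ is compact, and
\[\diam(M,g(t_k)) \leq K \, Q^{-1/2}, \qquad \inf_M u(\cdot,t_k) \geq K^{-1} Q.\]
The diameter is nonincreasing in time, and the minimum of the scalar curvature is nondecreasing. This completes the proof of Theorem \ref{interior}.

\section{Applications}

In this final section, we prove Theorems \ref{ancient}, \ref{soliton}, and \ref{symmetric}. \\

\textbf{Proof of Theorem \ref{ancient}.}
Since the solution is not flat, there is a point $(x_0,t_0)$ where $\scal>0$. The solution is ancient, so Theorem \ref{interior} applies at every such point. In particular, $M$ is compact. By the uniqueness of the Ricci flow on compact manifolds, $g(t)$ is not flat for any $t \leq t_0$.

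Let $Q(t) = \max_M \scal_{g(t)}$. For $t \leq t_0$, Theorem \ref{interior} gives
\[\min_M \scal_{g(t)} \geq A^{-1} Q(t), \qquad \diam(M,g(t)) \leq A \, Q(t)^{-1/2}.\]
We have $\frac{2}{n} \, \scal^2 \leq \Box \scal \leq 2 \, \scal^2$. As the solution exists up to time $0$, the first inequality implies $\min_M \scal_{g(t)} \leq \frac{n}{2|t|}$. The second inequality implies $Q(t)^{-1} \leq Q(t_0)^{-1} + 2(t_0-t)$. Hence $Q(t) \geq \frac{1}{3|t|}$ for all sufficiently negative $t$, and the assertion follows. \\

The remaining proofs use the following volume bound.

\begin{lemma}
\label{noncollapsing}
Let $(N,h)$ be a compact, simply connected manifold with $|\sec| \leq 1$ and $\Ric \geq \lambda \, h$ for some $\lambda>0$. Suppose that $\pi_2(N)$ is finite, or that $\chi(N) \neq 0$, or that $N$ is even-dimensional with $\sec>0$. Then $\vol(N,h) \geq v$, where $v>0$ depends only on $\lambda$ and $\dim N$.
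\end{lemma}

\textbf{Proof.}
In the first case, Petrunin and Tuschmann \cite{PT1} have shown that the injectivity radius is bounded from below in terms of $\lambda$ and $\dim N$. In the second case, the assertion follows from the Chern-Gauss-Bonnet formula. In the third case, it follows from Klingenberg's injectivity radius estimate. \\

\textbf{Proof of Theorem \ref{soliton}.}
By Theorem \ref{ancient}, the metrics $|t|^{-1} g(t)$ have uniformly bounded curvature and diameter, and uniformly positive Ricci curvature, for all sufficiently negative $t$. In particular, $\pi_1(M)$ is finite. Applying Lemma \ref{noncollapsing} to the universal cover gives the lower bound for the volume.

By Hamilton's compactness theorem \cite{Hamilton}, the solutions $|t_k|^{-1} g(|t_k| \, t)$ subconverge smoothly, modulo diffeomorphisms, to a solution $g_\infty(t)$, $t<0$, on $M$. Perelman's entropy $\mu(g(t),-t)$ is scale invariant and nondecreasing in $t$. It is bounded as $t \to -\infty$, since the metrics $|t|^{-1} g(t)$ are precompact. Therefore it has a finite limit, and $\mu(g_\infty(t),-t)$ is constant. By \cite{Perelman}, Section 3, $g_\infty$ is a gradient shrinking soliton. \\

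\textbf{Proof of Theorem \ref{symmetric}.}
Since the solution is ancient, $(M,g(t)) \times \mathbb{R}^2$ has nonnegative isotropic curvature. For $n=3$, this is due to Chen \cite{Chen}. For $n \geq 4$, see \cite{BCW}, Lemma 4.2, and \cite{Li-Ni}, Proposition 6.2. In particular, $\sec \geq 0$. If the solution is not flat, then Theorem \ref{ancient} applies, and the universal cover $\tilde{M}$ is compact.

Fix a sufficiently negative time $t$, and decompose $(\tilde{M},g(t))$ into irreducible factors. By a theorem of Brendle and Schoen \cite{Brendle-Schoen}, each factor of dimension at least $4$ is diffeomorphic to a sphere, or biholomorphic to a complex projective space, or isometric to a compact symmetric space. An irreducible, simply connected, compact symmetric space with infinite $\pi_2$ is Hermitian, so its Euler characteristic is positive. A factor of dimension $2$ has $\chi=2$, and a factor of dimension $3$ has $\pi_2=0$. Thus Lemma \ref{noncollapsing} applies to each factor after rescaling. This gives
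\[\vol(\tilde{M},g(t)) \geq c \, |t|^{n/2},\]
where $c>0$ is independent of $t$.

The scalar curvature is comparable to $|t|^{-1}$, and the diameter of $\tilde{M}$ is at most $C\sqrt{|t|}$ by Myers' theorem. The Bishop-Gromov inequality now shows that, on some interval $(-\infty,t_1]$, the solution on $\tilde{M}$ is $\kappa$-noncollapsed at all scales. It is also of Type I and has nonnegative complex sectional curvature. By the theorem of Lynch and Royo Abrego \cite{LR}, it is a symmetric space for $t \leq t_1$. The Ricci flow on a compact manifold preserves isometries, so this remains true for all $t<0$. \\

Finally, we record a consequence of Theorem \ref{interior} for finite-time singularities. No topological assumption is needed here.

\begin{corollary}
\label{finite.time}
Let $n \geq 3$, and let $\varepsilon = \varepsilon(n,\rho)$ be as in Theorem \ref{interior}. Suppose that $g(t)$, $t \in [0,T)$, is a $(\rho,\varepsilon)$-pinched solution on a compact manifold $M$ which becomes singular at time $T<\infty$. Then every sequence $t_k \to T$ has a subsequence along which $(T-t_k)^{-1} g(t_k)$ converges smoothly, modulo diffeomorphisms, to a gradient shrinking soliton on $M$.
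\end{corollary}

\textbf{Proof.}
The maximum principle gives $\max_M \scal_{g(t)} \geq \frac{1}{2(T-t)}$ and $\min_M \scal_{g(t)} \leq \frac{n}{2(T-t)}$. By Theorem \ref{interior}, the metrics $(T-t)^{-1} g(t)$ have uniformly bounded curvature and diameter as $t \to T$. Their volumes are bounded from below by Perelman's no local collapsing theorem \cite{Perelman}. We can now argue as in the proof of Theorem \ref{soliton}, using the monotonicity of $\mu(g(t),T-t)$.

\end{document}
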